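# Uniqueness in the inverse boundary value problem for Maxwell's equations in birefringent media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Maxwell's equations in a bounded domain of $\mathbf R^3$ with smooth, anisotropic and mutually independent permittivity and permeability. We show that boundary measurements, in a frequency interval or in the time domain, determine both tensors up to one change of coordinates, unless the medium contains a body all of whose normals are optic axes. No analyticity, smallness, genericity or convexity is assumed. In a non-magnetic medium the permittivity is determined exactly.

## 1 Introduction

This paper concerns the recovery of an electromagnetic medium in which the speed of a wave depends on its polarization. For isotropic media, uniqueness in the inverse boundary value problem was proved by P. Ola, L. Päivärinta and E. Somersalo [OPS]. For anisotropic media, the global results of Y. Kurylev, M. Lassas and E. Somersalo in the time domain [KLS] and of C. Kenig, M. Salo and G. Uhlmann at a fixed frequency [KSU] require the permittivity and the permeability to be proportional. There is then a single travel time metric. This assumption fails in every birefringent crystal, and the boundary control method used in [KLS] depends on it. For independent tensors, boundary determination was studied in [HT].

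The anisotropic Calderón problem for one smooth tensor has recently been solved [OAI], [CFKU]. At low frequency this determines each of our two tensors up to its own diffeomorphism. The remaining question, which we study here, is whether the two diffeomorphisms are the same.

Let $\Omega\subset\mathbf R^3$ be a bounded domain with smooth connected boundary and unit normal $\nu$. A *medium* is a pair $(\varepsilon,\mu)$ of smooth, real, symmetric, positive definite matrix functions on $\overline\Omega$. We consider two kinds of data.

**Frequency domain:**

i. The admittance maps $\nu\times E\mapsto\nu\times H$ of the system
$$\operatorname{curl}E=i\omega\mu H,\qquad \operatorname{curl}H=-i\omega\varepsilon E,$$
for the non-resonant $\omega$ in some open interval of $\mathbf R_+$.

**Time domain:**

ii. The response operator $\nu\times E\mapsto\nu\times H$ on $\partial\Omega\times\mathbf R_+$ of the system $\varepsilon\partial_tE=\operatorname{curl}H$, $\mu\partial_tH=-\operatorname{curl}E$ with zero initial data.

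Let $\Phi$ be a diffeomorphism of $\overline\Omega$ with $\Phi|_{\partial\Omega}=id$. These data do not change if both tensors are replaced by their pull-backs,
$$\Phi^*\varepsilon=(\det D\Phi)(D\Phi)^{-1}(\varepsilon\circ\Phi)(D\Phi)^{-T}.$$

A vector $n\neq0$ is an *optic axis* at $x$ if the quadratic forms $\varepsilon(x)^{-1}$ and $\mu(x)^{-1}$ are proportional on the plane $n^\perp$. This means that the two plane waves with normal $n$ have the same speed. There are three cases.

- If $\mu^{-1}\varepsilon$ has three distinct eigenvalues, the point is biaxial. There are two axes, and they depend smoothly on $x$.
- If it has two, the point is uniaxial. The only axis is the eigenvector of the simple eigenvalue.
- If $\varepsilon(x)$ and $\mu(x)$ are proportional, every direction is an axis.

We call $n$ an *exterior normal* of a compact set $K$ at $p\in K$ if there is an open ball $W$, disjoint from $K$, whose boundary passes through $p$ with normal $n$. An *optic barrier* is a compact set $K\subset\overline\Omega$ with non-empty interior, all of whose exterior normals are optic axes.

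We prove the following uniqueness theorem.

**Theorem 1** *Assume that $(\varepsilon,\mu)$ has no optic barrier. Let $(\varepsilon',\mu')$ be any medium with the same data i. or ii. Then there is a diffeomorphism $\Phi$ of $\overline\Omega$, $\Phi|_{\partial\Omega}=id$, such that*
$$\varepsilon'=\Phi^*\varepsilon,\qquad\mu'=\Phi^*\mu .$$
*In particular, if $\mu=\mu'=I$, then $\varepsilon'=\varepsilon$.*

The hypothesis can be checked directly on a given medium.

**Proposition 1** *There is no optic barrier in either of the following cases.*

*(a) There is $\rho\in C^\infty(\overline\Omega)$ whose gradient is nowhere zero and nowhere an optic axis.*

*(b) The subset of $\Omega$ where $\varepsilon$ and $\mu$ are not proportional is connected, and no piece of a smooth surface in $\overline\Omega$ is everywhere normal to an optic axis.*

For instance, (a) holds whenever some fixed direction is never an optic axis. This includes all media uniformly close to a homogeneous birefringent crystal. It also includes all uniaxial media whose axis stays horizontal, such as a cholesteric liquid crystal.

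We do not settle the problem for media which have a barrier, for example those with $\varepsilon$ proportional to $\mu$ on an open set; see Section 7.3.

Theorem 1 will be reduced to a statement about static fields. Put
$$P=-\operatorname{div}\varepsilon\nabla,\qquad Q=-\operatorname{div}\mu\nabla,\qquad \Psi^*A=(D\Psi)^TA\circ\Psi .$$

**Theorem 2** *Let $\Psi$ be a diffeomorphism of $\overline\Omega$ with $\Psi|_{\partial\Omega}=id$. Assume that*
$$\int_\Omega\varepsilon\nabla u\cdot(\Psi^*A-A)\,dx=0\tag{1}$$
*for all $u,w,A$, smooth in $\overline\Omega$, with $Pu=0$ and $\operatorname{curl}A=\mu\nabla w$. If $(\varepsilon,\mu)$ has no optic barrier, then $\Psi=id$.*

From [OAI] and [CFKU] we take, besides their uniqueness theorem, the following strategy. A kernel which solves one elliptic equation in each variable is continued from a cross towards the diagonal, and its flux is then tested on local solutions. In those papers the two equations have the same principal part at the point where the continuation starts. Here they do not, and the continuation is obstructed in certain directions. The new steps are the determination of a minimal convex set carrying the singularities (Section 4) and a shrinking argument which avoids the obstructed directions (Section 5).

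Section 2 contains the reduction to Theorem 2, which is proved in Sections 3–6. In Section 7 we prove Proposition 1 and give an application to impedance tomography. Two continuation lemmas are proved in Appendix 1, and a boundary computation is given in Appendix 2. We write $\varepsilon[\theta]=\theta\cdot\varepsilon\theta$, also for complex $\theta$.

## 2 Reduction of the Maxwell data to static data

We use the following result ([OAI], Theorem 1.1 and its full-boundary corollary; [CFKU], Corollary 1.2). It is stated there for metrics, and we apply it to $g=(\det\gamma)\gamma^{-1}$.

**Theorem A** *Let $\gamma,\gamma'$ be smooth, real, symmetric, positive definite matrix functions on $\overline\Omega$. If $\operatorname{div}\gamma\nabla$ and $\operatorname{div}\gamma'\nabla$ have the same Dirichlet-to-Neumann map, then $\gamma'=\Phi^*\gamma$ for a diffeomorphism $\Phi$ of $\overline\Omega$ with $\Phi|_{\partial\Omega}=id$.*

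Consider the form
$$a_z(E,\widetilde E)=\int_\Omega\left(\mu^{-1}\operatorname{curl}E\cdot\operatorname{curl}\widetilde E+z\,\varepsilon E\cdot\widetilde E\right)dx .$$
Let $E_z$ satisfy $\nu\times E_z=f$ and $a_z(E_z,\cdot)=0$ on $H_0(\operatorname{curl})$. Put $\mathcal E_z(f,g)=a_z(E_z,\widetilde E)$, where $\nu\times\widetilde E=g$. This function of $z$ is holomorphic outside a discrete subset of $(-\infty,0]$.

By integration by parts, data i. give $\mathcal E_z$ for $z=-\omega^2$ in an interval. The Laplace transform of data ii. gives it for $z>0$. Thus either kind of data determines $\mathcal E_z$ for all $z>0$.

We now let $z\to0$ (compare [La]). Since $\partial\Omega$ is connected, every smooth divergence-free field in $\overline\Omega$ is a curl. Let $\operatorname{curl}A=\mu\nabla w$, $f=\nu\times A$ and $R=E_z-A$. Then $a_z(R,R)=-z\int\varepsilon A\cdot R$, so that
$$\|R\|_{L^2}=O(1),\qquad \|\operatorname{curl}R\|_{L^2}=O(z^{1/2}).$$
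If $Pu=0$, then $\varepsilon\nabla u$ is a curl, and hence $\int\varepsilon\nabla u\cdot R\to0$. Therefore
$$\mathcal E_z(f,f)\to\int_\Omega\mu[\nabla w]\,dx,\qquad z^{-1}\mathcal E_z(f,\nu\times\nabla u)\to\int_\Omega\varepsilon\nabla u\cdot A\,dx.\tag{2}$$

Suppose that two media have the same data. The second limit with $A=\nabla u$ shows that $\varepsilon$ and $\varepsilon'$ have the same Dirichlet-to-Neumann map.

Next, let $w'$ solve the $\mu'$-equation with the same Neumann data as $w$. The field $\mu'\nabla w'$ has the least energy among divergence-free fields with its normal trace, and $\operatorname{curl}E_z'$ is such a field. So $\mathcal E'_z(f,f)\ge\int\mu'[\nabla w']$, and (2) gives $\int\mu[\nabla w]\ge\int\mu'[\nabla w']$. By symmetry equality holds. Hence $\mu$ and $\mu'$ also have the same Dirichlet-to-Neumann map.

By Theorem A, after a change of coordinates in the second medium, we have $\varepsilon'=\varepsilon$ and $\mu'=\Psi^*\mu$ with $\Psi|_{\partial\Omega}=id$. The field $\Psi^*A$ has the same tangential trace as $A$, and its curl is $\mu'\nabla(w\circ\Psi)$. The second limit in (2) now gives (1).

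Thus Theorem 2 implies Theorem 1. For the last assertion of Theorem 1, note that $\Phi^*I=I$ makes $\Phi$ a Euclidean isometry fixing $\partial\Omega$.

## 3 The mixed kernel

Assume (1). Extend $\varepsilon,\mu$ to smooth positive definite matrices on $\mathbf R^3$, equal to $I$ outside a compact set. Extend $\Psi$ by the identity to a bi-Lipschitz map, and put $v=\Psi-id$.

Let $O$ be the unbounded component of $\mathbf R^3\setminus\operatorname{supp}v$, and let $K=\mathbf R^3\setminus O$. Then $K\subset\overline\Omega$ and $\Psi(K)=K$. If $v\not\equiv0$, then $K$ has non-empty interior. It suffices to show that every exterior normal of $K$ is an optic axis.

Let $G(x,y)$ be the fundamental solution of $Q$ vanishing at infinity. It is comparable to $|x-y|^{-1}$ [LSW], and its derivatives of order $j$ are $O(|x-y|^{-1-j})$ on bounded sets. Write $\Psi^\#\mathbf B=(\det D\Psi)(D\Psi)^{-1}\mathbf B\circ\Psi$, so that $\operatorname{curl}\Psi^*A=\Psi^\#\operatorname{curl}A$. For $y\in O$ put
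$$\mathbf B_y=\mu\nabla G(\cdot,y),\qquad J_y=\Psi^\#\mathbf B_y-\mathbf B_y .$$
The field $J_y$ is bounded, divergence-free and supported in $K$. Correcting its Biot–Savart field by a gradient, we obtain the unique $e_y\in L^2(\mathbf R^3)$ with
$$\operatorname{curl}e_y=J_y,\qquad\operatorname{div}\varepsilon e_y=0,\qquad\|e_y\|_{L^2}\le C\|J_y\|_{L^{6/5}}.\tag{3}$$
By linearity, $Q_ye_y=0$.

**Lemma 1** *We have $e_y(x)=0$ for $x,y\in O$.*

**Proof.** Let $y\notin\overline\Omega$, and choose $A$ with $\operatorname{curl}A=\mathbf B_y$ in $\overline\Omega$. Choose $\phi\in H^1_0(\Omega)$ so that $\Psi^*A-A-\nabla\phi$ is $\varepsilon$-orthogonal to $\nabla H_0^1(\Omega)$. By (1) this field is $\varepsilon$-orthogonal to all gradients. Its tangential trace vanishes, so its extension by zero solves (3). Hence $e_y=0$ outside $\overline\Omega$.

In $O$ the field $e_y$ is locally the gradient of a solution of $Pu=0$. The claim follows by unique continuation, first in $x$ and then in $y$. $\square$

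Suppose now that $K$ has an exterior normal $n$ at $p$ which is **not** an optic axis. Let $W\subset O$ be the corresponding ball, let $n$ be the unit normal pointing out of $W$, and put $d(x)=\operatorname{dist}(x,W)$. We shall prove that $v=0$ near $p$. This gives $p\in O$, a contradiction.

We write $\varepsilon_0=\varepsilon(p)$, $\mu_0=\mu(p)$, and $P_0,Q_0$ for the operators with these constant coefficients. The matrices $\varepsilon_0$ and $\mu_0$ are not proportional.

**Lemma 2** *Near $p$ we have $|Dv|\le Cd$ almost everywhere, and $|v|\le Cd^2$.*

**Proof.** Since $v=0$ in $W$, this is clear if $v$ is $C^{1,1}$ near $p$. That is so when $p\in\Omega$. It is also so when $p\in\partial\Omega$ and $n$ is normal to $\partial\Omega$, since then $Dv=0$ on $\partial\Omega$ near $p$ by Appendix 2.

In the remaining case $\partial W$ and $\partial\Omega$ are transversal. Then $\operatorname{dist}(x,W\cap\Omega)\le Cd(x)$ for $x\in\Omega$ near $p$, and we use the smoothness of $v$ in $\overline\Omega$. $\square$

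Introduce the homotopy operator
$$(\mathcal K\mathbf B)(x)=\int_0^1(I+sDv(x))^T\big(\mathbf B(x+sv(x))\times v(x)\big)\,ds .\tag{4}$$
By Cartan's formula, $\operatorname{curl}\mathcal K\mathbf B=\Psi^\#\mathbf B-\mathbf B$ if $\mathbf B$ is divergence-free near the segments $[x,\Psi(x)]$.

Put $F(x,y)=\mathcal K\mathbf B_y(x)$. This is defined and satisfies $Q_yF=0$ for all $y\notin[x,\Psi(x)]$. It tends to zero as $y\to\infty$, and it vanishes for $x\in W$. For $x,y$ near $p$,
$$|F(x,y)|\le C|v(x)|\,|x-y|^{-2}\quad\text{if }|x-y|\ge2|v(x)|.\tag{5}$$

If $y\in W$, then $|x-y|\ge d(x)$. Lemma 2 therefore shows that, for $y\in W$ near $p$, the function $F(\cdot,y)$ is uniformly bounded near $p$, and $|J_y(x)|\le C|x-y|^{-1}$. So $e_y$ is uniformly bounded in $L^2$.

The field $e_y-F(\cdot,y)$ is curl-free near $p$ and vanishes in $W$. We write it as $\nabla_x\psi(x,y)$, with $\psi=0$ for $x\in W$. Then
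$$P_x\psi=\operatorname{div}_x(\varepsilon F),\qquad Q_y\psi=0.\tag{6}$$
By interior elliptic estimates, $\psi$ is bounded and continuous on $Y\times(W\cap Y)$ for some ball $Y$ centered at $p$.

By a *solution* we mean a continuous distributional solution of (6). By a *joint solution* we mean a solution of $P_xf=Q_yf=0$. Joint solutions are smooth and have the unique continuation property. Two remarks will be used repeatedly.

*Rescaling.* Put $x=x_0+h\xi$, $y=x_0+h\eta$, and replace $v,G,F$ by $v/h,hG,hF$. Then (4)–(6) keep their form. The coefficients tend to $\varepsilon_0,\mu_0$ in $C^\infty_{loc}$ as $x_0\to p$ and $h\to0$.

*Removing the source.* Let $D_1\times D_2$ be a bounded product in the rescaled variables, with $D_1$ a ball, on which $|\xi-\eta|\ge\max(c,2|v|)$ for some $c>0$. Solve the first equation in (6) in $D_1$ with zero boundary values. By (5) this gives a uniformly bounded solution of (6). Subtracting it, we can apply the lemmas of Appendix 1 to solutions of (6), at the cost of an additive constant in the bounds.

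**Lemma 3** *There are $C_0$ and a ball $X$ centered at $p$ such that $\psi$ continues to a bounded solution on $\{x\in X,\ |y-x|>C_0d(x)\}$. This solution tends to zero as $y\to\infty$ and vanishes for $x\in W$.*

**Proof.** Rescale at a point $q\in\partial W$ near $p$, with $0<h\le h_0$ and $h_0$ small. With $a=1/100$, take
$$E_1=B(-an,a),\quad U_1=B(-an,a+\delta),\quad D_1=B(-an,2a),$$
$$E_2=B(-n,\tfrac14),\quad U_2=\{\tfrac12<|\eta|<2\},\quad D_2=\{\tfrac14<|\eta|<4\}.$$
Both $E_j$ lie in the rescaled $W$. So $\psi$ is defined on $D_1\times E_2$, and we set it equal to zero on $E_1\times D_2$.

As explained in Appendix 1, inequality (14) holds with some $\vartheta_2>0$, and with $\vartheta_1\to1$ as $\delta\to0$. Fix a small $\delta$ with $\vartheta_1+\vartheta_2>1$. Lemma 6 gives a uniformly bounded solution on $U_1\times U_2$, which agrees with $\psi$ for $y\in W$.

For fixed $x$, restrict these solutions to the annuli $\frac23h<|y-x|<\frac32h$. The intersections of such annuli are connected and meet $W$. The solutions therefore glue, with each other and with the zero solution over $W$, to a bounded solution for $C_0d(x)<|y-x|<h_0$.

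Take $\chi\in C_0^\infty(B(p,h_0/2))$ equal to one on $B(p,h_0/4)$, and take $X$ small. Put
$$\widetilde\psi=\chi\psi-G([Q,\chi]\psi),$$
with all operators acting in $y$. The same operation leaves $F$ unchanged, so $\widetilde\psi$ is a solution, and it decays at infinity. The difference $\widetilde\psi-\psi$ is a joint solution which vanishes for $x\in W$. Hence it is zero. $\square$

From now on $\psi$ denotes this continuation. For $x$ in an open subset of $X$, let $\mathcal A_x$ be compact convex sets containing $[x,\Psi(x)]$, such that $\{(x,y):y\notin\mathcal A_x\}$ is open. We say that $\psi$ *continues off $\mathcal A_x$ with bound $N$* if there is a solution on this open set which is bounded by $N$ and equals $\psi$ for large $|y|$.

The union of two compact convex sets containing $x$ has connected complement. By unique continuation in $y$, continuations off $\mathcal A_x$ and off $\mathcal A'_x$ therefore always glue to a continuation off $\mathcal A_x\cap\mathcal A'_x$.

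## 4 Continuation to the complement of a thin cone

The next lemma removes a cap from $\mathcal A_x$. We use it with two scale functions: a constant $r(x)=r$, for which we put $\lambda=0$, and $r(x)=d(x)$, for which we put $\lambda=1$. We write $Z=(y-x)/r(x)$, and $\mathcal A^\delta$ denotes the closed $\delta$-neighborhood of $\mathcal A$.

**Lemma 4** *Let $B$ be a closed ball containing $0$. Let $Z_1\ne0$ be a point of $\partial B$ with outer unit normal $\theta$. Assume that*
$$L\varepsilon_0L^T\theta\ \text{ and }\ \mu_0\theta\ \text{ are linearly independent},\qquad L=I+\lambda Z_1n^T.\tag{7}$$
*Then there are $a,\delta,C>0$ such that the following holds when $|x_0-p|$ and $h=r(x_0)>0$ are small.*

*Let $\mathcal A\subset B^\delta$ be compact and convex. Suppose that over $B(x_0,h/2)$ we have $|v|\le\delta h$, and $\psi$ continues off $x+r(x)\mathcal A$ with bound $N$. Then over a neighborhood of $x_0$ it continues off*
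$$x+r(x)\big(\mathcal A\cap\{\theta\cdot Z\le\theta\cdot Z_1-a\}\big)$$
*with bound $C(N+1)$.*

**Proof.** Let $B$ have center $Z_c$ and radius $R$. After rescaling at $x_0$, the variable $Z$ is as close as we like to $(\eta-\xi)/(1+\lambda n\cdot\xi)$. Consider the convex function
$$\rho(\xi,\eta)=|\eta-\xi-(1+\lambda n\cdot\xi)Z_c|-R(1+\lambda n\cdot\xi).$$
It vanishes at $(0,Z_1)$, where its gradient is $(-L^T\theta,\theta)$. Its Hessian vanishes on a tangent vector $(\dot\xi,\dot\eta)$ only if $\dot\eta=L\dot\xi$. By (7), the hypotheses of Lemma 7 hold.

Take for $\mathcal V$ a small product of balls on which $|\eta-\xi|\ge|Z_1|/2$, and let $\mathcal U$ be the neighborhood given by Lemma 7. Choose $a<\theta\cdot Z_1/2$ so small that, for $x$ near $x_0$, the fiber of $\mathcal U$ contains the cap
$$\mathcal C=\{|Z-Z_c|<R+a,\ \ \theta\cdot Z>\theta\cdot Z_1-a\}.$$
Take $\delta$ much smaller than $a$. Then $\psi$ is defined on $\mathcal V\cap\{\rho>3\delta\}$. Lemma 7 gives a solution on $\mathcal U$, bounded by $C(N+1)$, which equals $\psi$ on the part of $\mathcal C$ where $|Z-Z_c|>R+a/2$.

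Every point of $\mathcal C\setminus\mathcal A$ is joined to that part by a ray which is orthogonal to $\theta$ and avoids the convex set $\mathcal A$. So the two solutions agree on $\mathcal C\setminus\mathcal A$, and they glue. $\square$

For a positive definite matrix $\gamma$ put $\gamma^\flat[\theta]=\min_t\gamma[\theta+tn]$. This form on $\mathbf R^3/\mathbf Rn$ is dual to $\gamma^{-1}|_{n^\perp}$. Our assumption on $n$ thus says that
$$\varepsilon_0^\flat\ \text{ and }\ \mu_0^\flat\ \text{ are not proportional}.\tag{8}$$

**Proposition 2** *Let $\delta>0$. For $x\notin\overline W$ in some neighborhood of $p$, $\psi$ continues off $\overline B(x,\delta d(x))$ with a finite bound.*

**Proof.** Call a compact convex set $\mathcal A\ni0$ a *carrier* if, for every $\delta>0$, $\psi$ continues with a finite bound off $x+d(x)\mathcal A^\delta$ for $x\notin\overline W$ in some neighborhood of $p$.

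By Lemma 3, $\overline B(0,C_0)$ is a carrier. Since $\psi$ is already defined and bounded for $y\in W\cap Y$, so is $\overline B(0,C_0)\cap\{n\cdot Z\ge-1\}$. By gluing and compactness, the intersection $\mathcal A$ of all carriers is a carrier. We must show that $\mathcal A=\{0\}$.

Let $S$ be the support function of $\mathcal A$. Then
$$S\ge0,\qquad S(-n)\le1.\tag{9}$$
Suppose that $\mathcal A\ne\{0\}$. Then $\{S>0\}$ has a component $U$ which contains an open half-space.

By Alexandrov's theorem, $S$ is twice differentiable at almost every unit vector $\theta\in U$. At such a point put $Z_1=\nabla S(\theta)$, so that $Z_1\cdot\theta=S(\theta)>0$. For large $R$ and all unit $\theta'$,
$$S(\theta')\le Z_1\cdot\theta'+R(1-\theta\cdot\theta').$$
This means that $\mathcal A$ lies in a ball which touches it at $Z_1$ with normal $\theta$. If (7) held, Lemmas 2 and 4 would give a smaller carrier. So (7) fails. But
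$$L\varepsilon_0L^T\theta=\tfrac12\nabla_\theta\big(\varepsilon_0[\theta+S(\theta)n]\big).$$
Hence the gradient of the locally Lipschitz function $\varepsilon_0[\theta+S(\theta)n]/\mu_0[\theta]$ is a multiple of $\mu_0\theta$ almost everywhere in $U$. By homogeneity this gradient is also orthogonal to $\theta$, so it vanishes. The function therefore equals a constant $\kappa$ in $U$.

Put $\ell=\varepsilon_0n/\varepsilon_0[n]$. Completing the square, we obtain
$$(S(\theta)+\ell\cdot\theta)^2=q[\theta]\ \text{ in }U,\qquad q=(\kappa\mu_0-\varepsilon_0^\flat)/\varepsilon_0[n].$$
As $U$ contains a half-space, $q\ge0$. Consequently $\kappa>0$ and $q[n]>0$. If $q$ had rank one, minimization along $n$ would give $\kappa\mu_0^\flat=\varepsilon_0^\flat$, contrary to (8).

So $q$ has rank at least two, and its zero set does not disconnect $U$. Since $S$ is convex and $-\sqrt q$ is not convex on any open set,
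$$S(\theta)=\sqrt{q[\theta]}-\ell\cdot\theta\quad\text{in }U.$$
The right-hand side is the support function of a solid ellipse or ellipsoid. The set $U'$ where it is positive is a union of open half-spaces whose normals are not all collinear, so $U'$ is connected. By continuity, $U$ is open and closed in $U'$. Thus $U=U'$.

Since $\ell\cdot n=1$, we have $-n\in U'$ and $S(-n)=\sqrt{q[n]}+1>1$. This contradicts (9). $\square$

## 5 Continuation down to the scale of the displacement

For a constant scale function, (7) says that $\theta$ is not an eigenvector of $\mu_0^{-1}\varepsilon_0$. A smooth convex body always has normals which violate this condition. We therefore use a body with an edge.

Choose a unit vector $\theta_0$ which is not an eigenvector, and consider the lens
$$\mathcal L=\overline B(R_0\theta_0,R_0+1)\cap\overline B(-R_0\theta_0,R_0+1)\supset\overline B(0,1).$$
For large $R_0$, the normals of both faces are close to $\pm\theta_0$. So Lemma 4 applies at every point of $\partial\mathcal L$. Removing finitely many caps which cover $\partial\mathcal L$, we obtain $\gamma\in(0,1)$, $\delta\in(0,\gamma^2/2)$ and $C_1$ with the following property, for $x_0$ near $p$ and small $r$.

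(S) *Suppose that over $B(x_0,r)$ we have $|v|\le\delta r$, and $\psi$ continues off $x+r\mathcal L$ with bound $N$. Then near $x_0$ it continues off $x+\gamma^2r\mathcal L$ with bound $C_1(N+1)$.*

The loss of the factor $C_1$ is compensated as follows.

**Lemma 5** *For every $\kappa>0$ there is $R$ with the following property. Let $B(x_0,Rr)\subset B(p,1/R)$. Suppose that over $B(x_0,Rr)$ we have $|v|\le\delta r$, and $\psi$ continues off $x+\gamma^2r\mathcal L$ with bound $N$. Then*
$$|\psi(x_0,y)|\le\kappa N+R\quad\text{for }y\notin x_0+\gamma r\mathcal L .$$

**Proof.** Otherwise there are counterexamples with $R_j\to\infty$, and necessarily $N_j\to\infty$. Rescale at $x_j$ with $h=r_j$, and divide by $N_j$. By (5) the sources tend to zero. By comparison with $G$, the functions are uniformly $O(|\eta-\xi|^{-1})$.

Interior estimates in each variable give a subsequence which converges locally uniformly on $\{\eta-\xi\notin\gamma^2\mathcal L\}$. Its limit $\psi_0$ is a non-zero joint solution for $P_0,Q_0$, and $|\psi_0|\le C|\eta-\xi|^{-1}$.

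For $\zeta\in\mathbf C^3$ with $\mu_0[\zeta]=0$, put
$$m(\xi,\zeta)=\int e^{\zeta\cdot(\eta-\xi)}Q_0\big((1-\chi)\psi_0(\xi,\cdot)\big)\,d\eta .$$
Here $\chi\in C_0^\infty$ equals one near $\xi+\gamma^2\mathcal L$, and the integral does not depend on its choice. The function $m$ is bounded in $\xi$, and $\varepsilon_0[\nabla_\xi+\zeta]\,m=0$.

Let $\varphi$ have its Fourier transform in $C_0^\infty(\mathbf R^3\setminus0)$. For small $t$, the symbol of $\varepsilon_0[\nabla_\xi+t\zeta]$ has no zeros on a given compact subset of $\mathbf R^3\setminus0$. Hence $\int m(\xi,t\zeta)\varphi(\xi)\,d\xi=0$ for small $t$, and by analyticity for all $t$.

Thus $m(\cdot,\zeta)$ is a bounded polynomial, that is, a constant, and $\varepsilon_0[\zeta]m=0$. Since $\varepsilon_0$ and $\mu_0$ are not proportional, $\varepsilon_0[\zeta]\ne0$ on a dense subset of the cone $\mu_0[\zeta]=0$. So $m=0$.

The functions $(\zeta\cdot\eta)^l$ span the $Q_0$-harmonic polynomials. Hence all multipole moments of $\psi_0(\xi,\cdot)$ vanish, and $\psi_0=0$. This is a contradiction. $\square$

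**Proposition 3** *There is $C$ such that, for all $x$ near $p$, $\psi(x,\cdot)$ continues as a solution of $Q_y\psi=0$ to $\{|y-x|>C|v(x)|\}$ and is bounded there by $C$.*

**Proof.** For $x\in\overline W$ the function vanishes. Let $x_0\notin\overline W$. Take $R$ from Lemma 5 with $\kappa=1/(2C_1)$, and put
$$R'=\frac{R+1}{1-\gamma},\qquad r_j=\frac{\gamma^jd(x_0)}{2R'},\qquad B_j=B(x_0,R'r_j).$$
If $x_0$ is close to $p$, then $|Dv|\le\delta/(2R')$ in $B_0$. Moreover, by Proposition 2, $\psi$ continues over $B_0$ off $x+r_0\mathcal L$, with a bound $N_0$ independent of $x_0$.

Suppose that $\psi$ continues over $B_j$ off $x+r_j\mathcal L$ with bound $N_j$, and that $|v(x_0)|\le\delta r_j/2$. Then $|v|\le\delta r_j$ in $B_j$. Apply (S) and then Lemma 5. Since $R'-1-R=\gamma R'$, we obtain a continuation over $B_{j+1}$ off $x+r_{j+1}\mathcal L$ with bound
$$N_{j+1}=\tfrac12(N_j+1)+R.$$
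This sequence is bounded. The induction stops only when $r_j<2|v(x_0)|/\delta$, and it never stops if $v(x_0)=0$. $\square$

## 6 Proof of Theorem 2

We rescale at $p$ with a small factor $h$ and keep the notation. All constants below are independent of $h$. On bounded sets, $|v|=O(h)$, and all derivatives of $v$ in $\overline\Omega$ are bounded.

*The flux of the kernel.* Let $Qw=0$ in a large fixed ball. Put
$$Tw(x)=\int w\,Q_y\big((1-\chi)\psi(x,\cdot)\big)\,dy,$$
where $\chi$ is supported in that ball and equals one near the set where $\psi(x,\cdot)$ is not defined. The integral does not depend on $\chi$. With $G(z,\cdot)$ in place of $\psi(x,\cdot)$ it equals $w(z)$. So (6) gives
$$P(Tw)=\operatorname{div}\big(\varepsilon\,\mathcal K(\mu\nabla w)\big).\tag{10}$$

In particular $P(T1)=0$. As $T1=0$ in $W$, we have $T1=0$. We may therefore replace $w$ by $w-w(x)$ in the integral. Using Proposition 3 and a cutoff at the scale $|v(x)|$, or at an arbitrarily small scale if $v(x)=0$, we obtain
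$$|Tw(x)|\le C\|w\|_{C^1}|v(x)|^2.\tag{11}$$
Thus $Tw$ vanishes outside $\Omega$. By (10) and elliptic regularity, its derivatives in $\overline\Omega$ are locally bounded, uniformly in $h$.

We use eight solutions $w$ which converge in $C^\infty$, as $h\to0$, to a basis of the homogeneous $Q_0$-harmonic polynomials of degrees one and two. At each point, their jets $(\nabla w,D^2w)$ form a uniformly non-degenerate basis of the hyperplane defined by $Qw=0$.

*A transport inequality.* Define the matrix $M$, linear in $v$, by
$$M\xi=\varepsilon(\mu\xi\times v)=\Sigma\xi+\xi\times\alpha,\qquad\Sigma=\Sigma^T.$$
With $(\operatorname{div}M)_j=\sum_i\partial_iM_{ij}$, we have
$$\operatorname{div}M=\operatorname{div}\Sigma-\operatorname{curl}\alpha,\qquad\operatorname{tr}(\Sigma\mu^{-1})=0.$$

The matrix $\mu_0^{-1}\varepsilon_0$ has a simple eigenvalue whose eigenvector is not parallel to $n$. This is clear if $p$ is biaxial. If $p$ is uniaxial, the eigenvector is the optic axis. Continue it to a smooth eigenvector field $\theta_*$.

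At a given point, choose linear coordinates in which $\mu=I$, $\varepsilon=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)$, and $\theta_*$ is along the third axis. For cyclic $(i,j,k)$,
$$\Sigma_{ij}=\tfrac12(\lambda_i-\lambda_j)v_k,\qquad\Sigma_{ii}=0,\qquad\alpha_k=\tfrac12(\lambda_i+\lambda_j)v_k .$$
So the map $v\mapsto\alpha$ is invertible. The map $v\mapsto\Sigma\theta_*$ has constant rank two, and on its kernel $\alpha$ is parallel to $\theta_*$. Hence
$$\alpha=\varphi\,\theta_*+\mathcal R\Sigma,$$
where $\mathcal R$ is a smooth linear map and the scalar $\varphi$ is linear in $v$ with smooth coefficients.

Choose a smooth vector field $V$ with $\theta_*\cdot V=0$ and $n\cdot V(p)=1$. Since $\nabla\varphi\times\theta_*$ controls $V\varphi$, taking the curl gives, in $\Omega$,
$$|V\varphi|\le C\big(|\varphi|+|\Sigma|+|D\Sigma|+|\operatorname{div}M|\big),\qquad|v|\le C(|\varphi|+|\Sigma|).\tag{12}$$

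*Iteration.* For $1\le t\le2$, let $\Pi_t$ be the set swept out by the flow of $V$, in times between $-t$ and $t$, from the disc of radius $t$ tangent to $\partial W$ at its center $p$. For small $h$, every flow line in $\Pi_t$ starts in $W$.

Suppose that $|v|\le m$ in $\Pi_t$, with $m>0$ small, and put $l=m^{1/20}$. For functions bounded in $C^{40}(\overline\Omega)$, Taylor's formula and the cone property of $\Omega$ give
$$|D^kf(x)|\le Cl^{-k}\Big(\sup_{B(x,l)\cap\Omega}|f|+m^2\Big),\qquad k=1,2.\tag{13}$$
Each use of (13) decreases $t$ by at most $Cl$.

By (11) and (13), $P(Tw)=O(m^2l^{-2})$ in $\Omega$. By (4) and (13),
$$\varepsilon\,\mathcal K(\mu\nabla w)-M\nabla w=O(|v|^2+|v||Dv|)=O(m^2l^{-1}).$$
Therefore (10) and (13) yield
$$\operatorname{tr}(\Sigma D^2w)+\operatorname{div}M\cdot\nabla w=O(m^2l^{-2})$$
for the eight chosen solutions.

It follows that at each point $(\Sigma,\operatorname{div}M)$ differs by $O(m^2l^{-2})$ from a multiple of $(\mu,\operatorname{div}\mu)$. Since $\operatorname{tr}(\Sigma\mu^{-1})=0$, this multiple is itself $O(m^2l^{-2})$. One more use of (13) gives
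$$|\Sigma|+|D\Sigma|+|\operatorname{div}M|\le Cm^2l^{-3}.$$

The Lipschitz function $\varphi$ vanishes in $W$ and outside $\Omega$. By (12) and Gronwall's inequality along the flow lines,
$$|v|\le Cm^{37/20}\le m^{3/2}\quad\text{in }\Pi_{t-Cl}.$$

Start with $t=2$ and $m_0=O(h)$, and put $m_{j+1}=m_j^{3/2}$. For small $h$ we have $C\sum_jm_j^{1/20}<1$. Hence $v=0$ in $\Pi_1$, which is a neighborhood of $p$.

This is the contradiction sought in Section 3. So if $\Psi\ne id$, then $K$ is an optic barrier. Theorems 2 and 1 are proved. $\square$

## 7 Criteria and generalizations

### 7.1 Proof of Proposition 1

In case (a), the gradient of $\rho$ at a maximum point of $\rho|_K$ is an exterior normal of $K$, and it is not an optic axis.

In case (b), let $\Omega_0\subset\Omega$ be the set where the tensors are not proportional. It is dense, since an open subset of its complement would contain surfaces of the excluded kind.

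Suppose that $K$ is a barrier. At some point of $\partial\Omega$ the normal is not an optic axis, and this point cannot lie in $K$. So the connected set $\Omega_0$ meets both $K$ and its complement. Taking the point of $K$ nearest to a suitable outside point, we find an exterior normal $n$ at some $p\in\Omega_0$.

If possible, choose $p$ biaxial. Then all exterior normals close to $(p,n)$ lie in one smooth line field. If no such choice is possible, all exterior normals in $\Omega_0$ occur at uniaxial points. The same conclusion then holds with the eigenvector field of the eigenvalue which is simple at $p$.

Choose coordinates $(x',x_3)$ with $p=0$ and $x_3\le C|x'|^2$ on $K$ near $0$. Write the line field as $(-\tau(x),1)$, with $\tau(0)=0$. Fix a large $\Lambda$. For small $a\in\mathbf R^2$, let $m(a)$ be the maximum of $x_3-\frac\Lambda2|x'-a|^2$ over the part of $K$ in a small closed ball.

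A maximum point $x$ is close to $0$, and the paraboloid gives an exterior normal there. So $\Lambda(x'-a)=\tau(x)$, that is,
$$(a,m(a))=\Big(x'-\frac{\tau(x)}\Lambda,\ x_3-\frac{|\tau(x)|^2}{2\Lambda}\Big).$$
For large $\Lambda$ the right-hand side is a local diffeomorphism. Thus the maximum point $x(a)$ is unique, and it is a smooth function of $(a,m(a))$.

Uniqueness of the maximum point implies that $m\in C^1$ and $\nabla m=\tau(x(a))$. By induction $m$ is smooth. So $a\mapsto x(a)$ parametrizes a smooth surface in $K$, which is touched by a paraboloid at each of its points. Its normals are exterior normals of $K$, and hence optic axes. This contradicts (b). $\square$

### 7.2 Impedance tomography with magnetic measurements

Theorem 2 shows that magnetic measurements remove the coordinate ambiguity from the anisotropic Calderón problem.

**Corollary 1** *Let $\sigma,\sigma'$ be smooth anisotropic conductivities, and assume that $(\sigma,I)$ has no optic barrier. Suppose that, for every boundary voltage, the currents $j=\sigma\nabla u$ and $j'=\sigma'\nabla u'$ have the same normal trace and the same Biot–Savart field outside $\overline\Omega$. Then $\sigma=\sigma'$.*

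**Proof.** By Theorem A, $\sigma=\Psi^*\sigma'$. Hence $\int j'\cdot A=\int j\cdot\Psi^*A$.

The Biot–Savart field $H$ of $j-j'$ lies in $H^1_0(\Omega)$, with $\operatorname{div}H=0$ and $\operatorname{curl}H=j-j'$. If $\operatorname{curl}A=\nabla w$, then $\int(j-j')\cdot A=\int H\cdot\nabla w=0$. This is (1) for the medium $(\sigma,I)$, so $\Psi=id$. $\square$

### 7.3 Media with barriers

For two arbitrary media with the same data, the proof gives the following. After a change of coordinates in the second medium, $\varepsilon'=\varepsilon$ everywhere, and $\mu'=\mu$ either everywhere or outside an optic barrier of the first medium.

The hypothesis cannot be dropped from Theorem 2. Let $\Omega$ be the unit ball, $\varepsilon=\mu=I$, and let $\Psi$ be radial. Every admissible $A$ is a gradient plus a divergence-free field $x\times\nabla f$ tangent to the spheres. Both classes of fields are preserved by $\Psi^*$, and so (1) holds. To cross a barrier one would therefore have to use more of the data than the limits (2).

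## 8 Appendix 1

In this appendix the two operators have coefficients close in $C^\infty$ to those of $P_0$ and $Q_0$, and all constants are uniform. Lemma 6 is a cross theorem of the type proved in [Z] and [OAI]. Lemma 7 is a special case of [OAI], Proposition 3.3 (see also [CFKU], Proposition 2.2). We include proofs because we need uniform bounds.

Let $D$ be a bounded connected open set, and let $E\subset D$ and $U\Subset D$ be non-empty open sets. We consider the inequality
$$\sup_U|u|\le C\|u\|_{L^2(E)}^{\vartheta}\|u\|_{L^2(D)}^{1-\vartheta}\tag{14}$$
for solutions $u$ of one of the two homogeneous equations in $D$.

Use linear coordinates in which the constant coefficient operator is a multiple of $\Delta$. Suppose that $\nabla\phi\neq0$, and that the Hessian of $\phi$ has negative trace on every plane containing $\nabla\phi$. Then the Carleman estimate with weight $e^{-\tau\phi}$ holds, uniformly for nearby operators ([H], Chapter VIII).

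Let $\alpha<\gamma<\beta$, with $\phi<\gamma$ on $\overline U$. Let $\chi\in C_0^\infty(D)$ equal one near $\overline U$. Suppose that $\operatorname{supp}\nabla\chi$ is covered by $\{\phi\ge\beta\}$ and a compact subset of $E\cap\{\phi\ge\alpha\}$. Apply the Carleman estimate to $\chi u$, optimize in $\tau$, and use interior estimates. This gives (14) with
$$\vartheta=\frac{\beta-\gamma}{\beta-\alpha}.\tag{15}$$

For the concentric balls in Lemma 3, take $\phi=-e^{-\Lambda r}$ on an annulus, where $r$ is the distance to the center and $\Lambda$ is large. Cut off in $a-2\delta<r<a-\delta$ and in $r>3a/2$. The inner ball is controlled directly by $\|u\|_{L^2(E_1)}$, and (15) gives $\vartheta_1\to1$ as $\delta\to0$. A finite chain of such inequalities gives (14) for $E_2,U_2,D_2$ with some $\vartheta_2>0$.

**Lemma 6** *Assume (14) for $P$ on $(E_1,U_1,D_1)$ and for $Q$ on $(E_2,U_2,D_2)$, with $\vartheta_1+\vartheta_2>1$. Let $f$ be a bounded joint solution on $(D_1\times E_2)\cup(E_1\times D_2)$. Then there is a joint solution on $U_1\times U_2$, bounded by $C\sup|f|$, which equals $f$ on $(U_1\cap E_1)\times(U_2\cap E_2)$.*

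**Proof.** Let $\mathcal H_j$ be the space of $L^2$ solutions in $D_j$, and let $R_j$ be the restriction to $E_j$. It is an injective contraction. For $m\ge0$, let $\mathcal H_j^m$ be the spectral subspace of $|R_j|$ for the interval $(e^{-m-1},e^{-m}]$.

The spaces $R_j\mathcal H_j^m$ are closed and mutually orthogonal, and they span the closure of the range of $R_j$. Hence on $E_1\times E_2$ we have an orthogonal expansion
$$f=\sum_{m,k}f_{mk},\qquad f_{mk}\in\mathcal H_1^m\otimes\mathcal H_2^k.$$
The restriction of $f_{mk}$ to $D_1\times E_2$ is an orthogonal projection of $f|_{D_1\times E_2}$, and likewise on $E_1\times D_2$. Therefore
$$\|f_{mk}\|_{L^2(D_1\times D_2)}\le Ce^{\min(m,k)}\sup|f|.$$
By (14), evaluation at a point of $U_j$ has norm at most $Ce^{-\vartheta_jm}$ on $\mathcal H_j^m$. So on $U_1\times U_2$,
$$|f_{mk}|\le Ce^{\min(m,k)-\vartheta_1m-\vartheta_2k}\sup|f| .$$
These bounds are summable. $\square$

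**Lemma 7** *Let $\rho(\xi,\eta)$ be smooth and convex near $z_0$, with $\rho=0$, $\rho_\xi\ne0$ and $\rho_\eta\neq0$ at $z_0$. Assume that its Hessian at $z_0$ is positive on the vector*
$$\big(\varepsilon_0\rho_\xi/\varepsilon_0[\rho_\xi],\ -\mu_0\rho_\eta/\mu_0[\rho_\eta]\big).\tag{16}$$
*Then every neighborhood $\mathcal V$ of $z_0$ contains a neighborhood $\mathcal U$ with the following property, for all small $\delta'\ge0$. A bounded joint solution $f$ on $\mathcal V\cap\{\rho>\delta'\}$ coincides on $\mathcal U\cap\{\rho>\delta'\}$ with a joint solution on $\mathcal U$ which is bounded by $C\sup|f|$.*

**Proof.** Choose affine coordinates $(\xi',s)$ and $(\eta',t)$, centered at $z_0$, in which $P_0,Q_0$ are multiples of the Laplacian and $d\rho=-ds-dt$ at $0$. Then (16) is the vector $\partial_t-\partial_s$.

Put $\sigma=(s-t)/2$. Locally, $\{\rho\le0\}=\{s+t\ge\Gamma(\sigma,\xi',\eta')\}$, where $\Gamma$ vanishes to second order. By hypothesis, the quadratic part of $\Gamma$ is at least
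$$5\kappa\sigma^2+\sigma(b_1\cdot\xi'+b_2\cdot\eta')$$
for some $\kappa>0$ and $b_1,b_2\in\mathbf R^2$. Put
$$\phi_1=s-s\,b_1\cdot\xi'+\kappa|\xi'|^2-2\kappa s^2,\qquad \phi_2=t+t\,b_2\cdot\eta'+\kappa|\eta'|^2-2\kappa t^2 .$$
Both functions satisfy the condition for the Carleman estimate near $0$.

On $\{\rho=0\}$ we have $\phi_1+\phi_2\ge\kappa(\sigma^2+|\xi'|^2+|\eta'|^2)$, up to cubic terms. Moreover, $\phi_1+\phi_2$ increases at a positive rate with $s+t$. For a small $c>0$, use
$$\tilde s=\phi_1-c|\xi'|^2,\qquad\tilde t=\phi_2-c|\eta'|^2$$
as coordinates in place of $s,t$. Near $0$, the function $\rho$ then decreases in $\tilde s$ and in $\tilde t$, and
$$\rho>0\quad\text{wherever}\quad\tilde s+\tilde t<c(\tilde s^2+\tilde t^2).\tag{17}$$

For a small $\delta>0$ and $\iota=c\delta^2/100$, let
$$D_1=\{c|\xi'|^2<3\delta,\ |\tilde s|<\delta\},\qquad E_1=D_1\cap\{\tilde s<-\delta+8\iota\},$$
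$$U_1=\{c|\xi'|^2<\iota/2,\ -\delta+7\iota<\tilde s<\iota/2\}.$$
Define $D_2,E_2,U_2$ in the same way. By (17), the closure of $(D_1\times E_2)\cup(E_1\times D_2)$ lies in $\mathcal V\cap\{\rho>0\}$.

Formula (15) applies with $\alpha=-\delta+6\iota$, $\gamma=2\iota$ and $\beta=\delta-\iota$. It gives
$$\vartheta_1=\vartheta_2=\frac{\delta-3\iota}{2\delta-7\iota}>\frac12.$$
Lemma 6 provides the joint solution on $\mathcal U=U_1\times U_2$.

By decreasing $\tilde s$ and $\tilde t$, every point of $\mathcal U\cap\{\rho>\delta'\}$ can be joined within this set to $E_1\times E_2$. So the two functions agree on this set by unique continuation. $\square$

## 9 Appendix 2

Here we show that Lemma 1 implies $Dv(q)=0$ at every point $q\in\partial\Omega$ where the normal is not an optic axis.

Take $q=0$ and let $n=(0,0,1)$ be the inner normal. In this appendix $\varepsilon_0,\mu_0$ denote the values at $q$. Since $v=0$ on $\partial\Omega$, we have $Dv(0)=bn^T$ with $1+b_3>0$.

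Consider the fields $h^2(\partial_{y_3}e_y)(h\,\cdot)$ at $y=-hn$. Their curls are $O((1+|x|)^{-3})$, so the fields are bounded in $L^2$, as in (3). Let $e$ be a weak limit as $h\to0$. By Lemma 1 it is supported in $\{x_3\ge0\}$. It satisfies
$$\operatorname{div}\varepsilon_0e=0,\qquad\operatorname{curl}(e-F_0)=0\quad\text{in }\mathbf R^3.$$
Here $F_0=\mathcal K(\mu_0\nabla w)$ is formed with the displacement $\max(x_3,0)\,b$, and $w$ is the $Q_0$-potential of a vertical dipole at $-n$.

Take the Fourier transform in $x'$, with dual variable $k\in\mathbf R^2\setminus0$. Let
$$\zeta_1=(-ik,-\kappa_1),\quad\zeta_2=(ik,-\kappa_2),\qquad\varepsilon_0[\zeta_1]=\mu_0[\zeta_2]=0,\quad\operatorname{Re}\kappa_j>0.$$
For $x_3>0$ we have $\widehat w=c(k)e^{-\kappa_2x_3}$ with $c(k)\ne0$, and
$$\widehat F_0=c(k)\,(\mu_0\zeta_2\times b)\int_0^1x_3e^{-(\kappa_2-s\zeta_2\cdot b)x_3}\,ds .$$

For almost every $k$, $\widehat e-\widehat F_0=(ik\phi,\phi')$, where $\phi\in H^1(\mathbf R)$ vanishes for $x_3\le0$. Integration by parts shows that both this field and $\widehat e$ have zero integral against $\varepsilon_0\zeta_1e^{-\kappa_1x_3}$. The same is then true of $\widehat F_0$, that is,
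$$\frac{c(k)\det(\varepsilon_0\zeta_1,\mu_0\zeta_2,b)}{(\kappa_1+\kappa_2)(\kappa_1+\kappa_2-\zeta_2\cdot b)}=0.$$

Write $\varepsilon_0=\varepsilon_0^\flat+n_1n_1^T$ and $\mu_0=\mu_0^\flat+n_2n_2^T$, with $n_j\cdot n>0$. Identify $k$ with $(k,0)$, and put $\alpha=\varepsilon_0^\flat[k]^{1/2}$, $\beta=\mu_0^\flat[k]^{1/2}$. Then
$$\varepsilon_0\zeta_1=-i\varepsilon_0^\flat k-\alpha n_1,\qquad\mu_0\zeta_2=i\mu_0^\flat k-\beta n_2 .$$
The real and imaginary parts of the determinant give
$$\det(\varepsilon_0^\flat k,\mu_0^\flat k,b)=-\alpha\beta\det(n_1,n_2,b),\qquad \beta\det(\varepsilon_0^\flat k,n_2,b)=\alpha\det(n_1,\mu_0^\flat k,b).$$

The forms $\alpha^2$ and $\beta^2$ are positive definite and not proportional. So neither $\alpha\beta$ nor $\alpha/\beta$ is a rational function of $k$, and all four determinants vanish identically.

The horizontal vectors $\varepsilon_0^\flat k$ and $\mu_0^\flat k$ are independent for some $k$, so the first determinant gives $b_3=0$. Since $n_2$ is not horizontal, the third then shows that $b$ is parallel to $\varepsilon_0^\flat k$ for every $k$. Hence $b=0$. $\square$
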